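\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SAT}{SAT}
\DeclareMathOperator{\wt}{wt}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
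\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Counting $k$-SAT functions when $k$ grows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Is a typical $k$-SAT function on $n$ variables still unate when $k$ grows with $n$? For fixed $k$ it is, by a theorem of Balogh, Dong, Lidick\'y, Mani, and Zhao. Bollob\'as and Brightwell conjectured that there are $2^{(1+o(1))\binom nk}$ such functions whenever $k\le(1/2-c)n$.

We prove this conjecture and determine the number of $k$-SAT functions up to a factor $1+o(1)$ throughout its range. The number is
\[
(1+o(1))\,2^{n+\binom nk}\exp\left(\frac{n-k+2}{2^{n-k+1}}\binom n{k-1}\right).
\]
In particular, a typical function stops being unate within a window of bounded width around $k=(0.2270\ldots+o(1))n$. The proof combines an entropy bound with a stability theorem for irredundant families of subcubes.
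\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns the following question.
\begin{quote}
When $k$ grows with $n$, how many functions on $\{0,1\}^n$ are $k$-SAT functions, and are most of them unate?
\end{quote}
A \emph{clause} is a conjunction of $k$ literals on distinct variables from $x_1,\dots,x_n$. A \emph{formula} is a set of clauses, and the disjunction of its clauses is a \emph{$k$-SAT function}. So these functions are the indicators of unions of subcubes of codimension $k$. We write $\SAT(k;n)$ for their number, and we set
\[
N=\binom nk .
\]
A clause or formula is \emph{monotone} if all its literals are positive. A function is \emph{unate} if it has a formula that becomes monotone once some variables are negated. For $2\le k\le n/2$ there are $(1+o(1))2^{n+N}$ unate functions.

Bollob\'as, Brightwell, and Leader~\cite{BBL03} conjectured that for fixed $k\geq 2$ these are almost all of the $k$-SAT functions. Allen~\cite{All07} proved this for $k=2$, and Ilinca and Kahn~\cite{IK12} for $k=3$. Dong, Mani, and Zhao~\cite{DMZ} used hypergraph containers to reduce the conjecture to a Tur\'an problem, which they solved for $k=4$; an appendix by Mani and Yu treats $k=5$. Balogh, Dong, Lidick\'y, Mani, and Zhao then solved the Tur\'an problem for all $k$.

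\begin{theorem}[\cite{BDLMZ}]\label{thm:fixed}
For each fixed $k\ge2$, $\SAT(k;n)=(1+o(1))2^{n+N}$.
\end{theorem}

Much less has been established for growing $k$. The best upper bound we know of is $\SAT(k;n)\le 2^{\sqrt{\pi(k+1)}N}$ for $k\le n/2$, from~\cite{BBL03}. Bollob\'as and Brightwell, who also studied the quite different range $k\ge n/2$, predicted that the square root can be removed.

\begin{conj}[\cite{BB03}]\label{conj:BB}
Fix $c>0$. If $2\le k\le(1/2-c)n$, then $\SAT(k;n)=2^{(1+o(1))N}$.
\end{conj}

The authors of~\cite{BDLMZ} ask further for the threshold in $k$ below which a typical function is unate. They remark that the container method seems hard to apply once $k$ grows faster than $\log n$.

\subsection{Results}
We give an asymptotic formula in the whole range of Conjecture~\ref{conj:BB}. Let
\[
\lambda=\lambda(k,n)=\frac{n-k+2}{2^{n-k+1}}\binom n{k-1}.
\]

\begin{theorem}\label{thm:main}
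Fix $c>0$. As $n\to\infty$, uniformly for $2\le k\le(1/2-c)n$,
\[
\SAT(k;n)=(1+o(1))\,2^{n+N}e^{\lambda}.
\]
Thus a uniformly random $k$-SAT function is unate with probability $(1+o(1))e^{-\lambda}$.
\end{theorem}

Since $n+\lambda=o(N)$, we obtain the following.

\begin{cor}
Conjecture~\ref{conj:BB} is true.
\end{cor}

Let $h$ be the binary entropy function; all logarithms are to base $2$. The quantity $\lambda$ increases with $k$ in our range, and $\lambda=\Theta(\sqrt n\,2^{nh(k/n)+k-n})$ when $k=\Theta(n)$. This locates the threshold.

\begin{cor}
Let $\alpha=0.2270\ldots$ be the root of $h(\alpha)=1-\alpha$ in $(0,1/2)$, and let
\[
k^*=\alpha n-\frac{\log n}{2\log(2(1-\alpha)/\alpha)}.
\]
For $2\le k\le(1/2-c)n$, the proportion of $k$-SAT functions that are unate tends to $1$ if $k-k^*\to-\infty$, and to $0$ if $k-k^*\to+\infty$.
\end{cor}

The factor $e^\lambda$ comes from isolated clauses with one negative literal. Identify points of the cube with subsets of $[n]$. Such a clause can make a $(k-1)$-set true when at most one of the $n-k+1$ sets directly above it is false. For a random monotone formula, $\lambda$ is the expected number of $(k-1)$-sets where this is possible. A factor of the same kind occurs in Korshunov's formula~\cite{Kor81} for the number of monotone boolean functions.

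\begin{rem}
The constant $1/2$ cannot be increased. For $k\ge n/2$, branch on $2k-n$ variables and put an arbitrary monotone $(n-k)$-SAT function in each branch. This gives $\log\SAT(k;n)=\Omega(2^n/\sqrt n)$, which is exponentially larger than $N$ when $k\ge(1/2+c)n$. We do not treat the transition range $k=n/2-o(n)$.
\end{rem}

Our argument handles all $k$ above an absolute constant. For the finitely many smaller values we quote Theorem~\ref{thm:fixed}.

\subsection{Strategy}
A formula is \emph{minimal} if each of its clauses has a \emph{witness}, a point satisfying that clause and no other. The papers~\cite{IK12,DMZ,BDLMZ} count minimal formulae. For large $k$ there are too many of them.

\begin{example}
For each $(k-1)$-set $S$, choose $i\notin S$ and take the clause with positive literals on $S$ and the literal $\ol{x_i}$. The point $S$ is a witness, so the formula is minimal. This gives $(n-k+1)^{\binom n{k-1}}$ minimal formulae, which exceeds $2^{2N}$ for $3n/\log n\le k\le n/2$ and $n$ large.
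\end{example}

We therefore work with families of functions, at first for $k$ linear in $n$. The basic object is a \emph{tile}, the set of partial assignments lying between a clause and a point that satisfies it. If we reveal a random point one variable at a time, in random order, then we pass through any given tile with probability about $1/N$. The tiles of a minimal formula give disjoint events. This recovers Meshulam's bound~\cite{Mes92} on irredundant families of subcubes, and is a probabilistic form of Ellis's proof~\cite{Ell11} of that bound. We prove a stability version, which shows that a nearly extremal family is nearly unate.

Next we assign a weight to each family $\cF$ of functions. It measures how long the random process spends on partial assignments where the members of $\cF$ can disagree, and Shearer's inequality shows that it is at least $\log|\cF|$. An argument in the spirit of Kleitman and Winston~\cite{KW82} passes to a large subfamily whose weight is at most about $N$. If this subfamily has nearly $2^N$ members, then they differ mainly by switching single points on and off. We call the tiles at which such a switch is possible \emph{atoms}.

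Used directly, these steps lose too much for the stability theorem to apply. To reduce the loss, we first predict most atoms of a function from a very small sample of them. The remaining cost is then much smaller than the number of atoms that the function lacks. The same estimate holds for any part of the $k$th layer of the cube, so we can bound the local deviations from unateness one at a time. This use of entropy, approximation, and local defects is modeled on work on independent sets and antichains by Kahn~\cite{Kah02} and Sapozhenko~\cite{Sap87}.

\subsection{Outline}
Section~\ref{s:tools} collects tools. The proof then has three parts.

\smallskip
\emph{Part I. An extremal problem.} Section~\ref{s:pack} proves the stability theorem for tiles.

\smallskip
\emph{Part II. Typical structure.} Section~\ref{s:entropy} develops the entropy bound. Section~\ref{s:atoms} shows that functions with few atoms are rare.

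\smallskip
\emph{Part III. Sharp asymptotics.} Section~\ref{s:lower} proves the lower bound in Theorem~\ref{thm:main}. Section~\ref{s:linear} proves the upper bound for $k$ linear in $n$. Section~\ref{s:small} extends it to smaller $k$ by induction on $n$.

\section{Tools}\label{s:tools}

Except in Sections~\ref{s:lower} and~\ref{s:small}, we assume that
\[
cn\le k\le(1/2-c)n
\]
and that $n$ is large. Implied constants may depend on $c$. We put $\ell=\lceil\log^2n\rceil$.

A point $w\subseteq[n]$ is \emph{low} if $|w|<k$ and \emph{high} if $|w|>k$. It is a \emph{zero} or a \emph{one} of $f$ according to the value $f(w)$. An \emph{implicant} of $f$ is a clause that is satisfied only by ones of $f$, so $f$ is the disjunction of its implicants. The monotone clause on a $k$-set $A$ is denoted $x_A$. Since $k\le n/2$, if a point $w$ satisfies a clause, then so does some $k$-set that contains or is contained in $w$.

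\subsection{Standard inequalities}
We use the following results, where $H$ denotes entropy.
\begin{itemize}
\item (Shearer~\cite{CGFS86}.) If index sets $T$ have weights $\theta_T\ge0$ and each index lies in sets of total weight at least $1$, then $H((X_i)_i)\le\sum_T\theta_TH((X_i)_{i\in T})$.
\item (Bollob\'as~\cite{Bol65}.) If $A_i\cap B_j=\emptyset$ exactly when $i=j$, then $\sum_i\binom{|A_i|+|B_i|}{|B_i|}^{-1}\le1$.
\item (FKG~\cite{FKG}.) If the probability of a set is a positive log-convex function of its size, then any up-set and any down-set are negatively correlated.
\item (Kruskal--Katona, in the form of Lov\'asz~\cite[13.31]{Lov}.) A family of $\binom yr$ sets of size $r$, with $y\ge r$ real, has at least $\binom y{r-i}$ subsets of size $r-i$.
\item In a graph of maximum degree $D\geq 1$, each vertex lies in at most $(eD)^m$ connected sets of size $m$.
\end{itemize}
If $r=\Omega(n)$ and $\binom yr=n^{O(1)}$, then $y=r+O(1)$. This gives the following consequence of the Kruskal--Katona theorem, whose second half follows by taking complements.

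\begin{lemma}\label{lem:expand}
Fix $i\geq1$, and consider a family of $m=n^{O(1)}$ subsets of $[n]$ of size $r$. If $r=\Omega(n)$, its members have $\Omega(mn^i)$ subsets of size $r-i$. If $n-r=\Omega(n)$, they have $\Omega(mn^i)$ supersets of size $r+i$.
\end{lemma}

\subsection{The Johnson graph}
In the Johnson graph $J(n,k)$, two $k$-sets are adjacent if they share $k-1$ elements. Distances between $k$-sets refer to this graph. For a set $\cD$ of vertices in a disjoint union of copies of $J(n,k)$, let $\partial\cD$ be the number of edges leaving $\cD$, divided by the degree $k(n-k)$. The smallest nonzero Laplacian eigenvalue of $J(n,k)$ is $n$ (see~\cite[Section 9.1]{BCN}). Hence, within one copy,
\begin{equation}\label{eq:gap}
\partial\cD\ge\frac{|\cD|}n\left(1-\frac{|\cD|}N\right).
\end{equation}
Let $Q^d$ be the $d$-step transition kernel of the simple random walk. A set with small boundary is nearly determined by a small sample.

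\begin{lemma}\label{lem:sample}
Let $1\le d\le\log n$ and $\theta=n^{-d/4}$. Every $\cD$ has a subset $\cS$ with $|\cS|\le3\theta|\cD|$ such that $\widehat\cD=\{a:Q^d(a,\cS)\ge\theta/4\}$ satisfies $|\cD\triangle\widehat\cD|=O(d\,\partial\cD+\theta|\cD|)$.
\end{lemma}

\begin{proof}
A walk of length $d$ picks $2d$ elements to remove or insert, each uniformly from at least $cn$ options. If it goes from $A$ to $A'$, then at least $d$ picks lie in $A\triangle A'$ or repeat an earlier pick. So every entry of $Q^d$ is at most $4^d(4d/(cn))^d\le\theta^2$. Also
\[
\sum_{a\notin\cD}Q^d(a,\cD)=\sum_{a\in\cD}\bigl(1-Q^d(a,\cD)\bigr)\le d\,\partial\cD .
\]
Put each element of $\cD$ in $\cS$ independently with probability $\theta$. By Markov's inequality, $a\notin\cD$ lies in $\widehat\cD$ with probability at most $4Q^d(a,\cD)$. All but $2d\,\partial\cD$ elements $a\in\cD$ have $Q^d(a,\cD)\ge1/2$. Since $Q^d(a,\cS)$ has variance at most $\theta^3$, each of these is missed by $\widehat\cD$ with probability at most $16\theta$. Some outcome has both $|\cS|$ and $|\cD\triangle\widehat\cD|$ at most three times their means.
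\end{proof}

\section{A packing problem}\label{s:pack}

\subsection{Tiles and the random chain}

\begin{defn}[Face, tile]
A \emph{face} is a set of literals on distinct variables, and its \emph{length} is the number of literals. We write $\rho\preceq\sigma$ if every literal of $\rho$ is in $\sigma$. Clauses and points are regarded as faces of length $k$ and $n$. For a clause $C$ and a point $w\succeq C$, the \emph{tile} $[C,w]$ is the set of faces $\rho$ with $C\preceq\rho\preceq w$. We call $w$ its \emph{witness}. Its \emph{center} is obtained from $w$ by flipping the variables of $C$.
\end{defn}

A tile is determined by its center and the variable set of its clause. So the tiles form $2^n$ copies of $J(n,k)$, one for each center. A neighbor of $[C,w]$ is specified by a literal $u$ of $C$ and a literal $v$ of $w$ outside $C$. It is the tile
\begin{equation}\label{eq:nbr}
[C',w'],\qquad C'=C-u+\ol v,\quad w'=w-u-v+\ol u+\ol v .
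\end{equation}
The tiles $[x_A,A]$, whose center is the all-zero point, are called \emph{standard}.

\begin{defn}[Packing]
A \emph{packing} is a set of tiles in which the witness of each tile satisfies the clause of no other tile.
\end{defn}

No face of one tile in a packing lies below a face of another.

The \emph{random chain} $\rho_0\preceq\rho_1\preceq\dots\preceq\rho_n$ reveals a uniformly random point one variable at a time, in uniformly random order. It contains a given face $\rho$ of length $t$ with probability $\mu(\rho)=2^{-t}\binom nt^{-1}$. If $\sigma\preceq w$ and $\sigma$ has length $r$, then summing over the time at which $\sigma$ is completed gives
\begin{equation}\label{eq:meet}
\PP(\text{the chain has a face between $\sigma$ and $w$})=\binom nr^{-1}\sum_{t\le n}\binom{t-1}{r-1}2^{-t}=\frac{\PP(\mathrm{Bin}(n,1/2)\ge r)}{\binom nr}.
\end{equation}
In particular the chain meets each tile with probability $(1-e^{-\Omega(n)})/N$. It meets at most one tile of a packing.

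The faces of length $t$ in a tile have total measure $\binom tk2^{-t}/N$. This is $2/N$ times the probability that a fair coin shows its $(k+1)$st head on toss $t+1$. So every tile has the same measure $\mu_0=(2-e^{-\Omega(n)})/N$. Define the \emph{weight} of a face by
\[
\wt(\rho)=\mu(\rho)/\mu_0 .
\]
This is a probability measure on each tile $[C,w]$. Under it, the length is $2k+o(n)$ with probability $1-o(1)$, and lies between $3k/2$ and $(1-c)n$ with probability $1-e^{-\Omega(n)}$. Each literal of $w$ outside $C$ is present with the same probability
\[
s=\frac k{n-k}+o(1),
\]
which is bounded away from $0$ and $1$. Adding a literal to a face of length $t\geq k$ multiplies its weight by $(t+1)/(2(n-t))$. This ratio increases with $t$ and is at least $c/2$.

\subsection{Regions}
We need our estimates relative to an arbitrary nonempty family $\cB$ of $k$-sets, which we call a \emph{region}. Put $b=|\cB|$. We write $\eps$ for a \emph{negligible} quantity, meaning one that is $O(b/n^r)$ for every fixed $r$. Its value may change from line to line.

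\begin{defn}[Admissible tile]
A clause \emph{belongs to} $\cB$ if every $k$-set satisfying it is in $\cB$. A point is \emph{open} if all its $k$-subsets are in $\cB$; in particular low points are open. A tile $[C,w]$ is \emph{admissible} if $C$ belongs to $\cB$, $w$ is open, and $|w|\ge k-\ell$. For a set $\cA$ of admissible tiles, $\cA^+$ consists of $\cA$ and the standard tiles of all $k$-sets outside $\cB$.
\end{defn}

If $\cA$ is a packing, then so is $\cA^+$.

We attach a $k$-set $A^*$ to the random chain. If the chain reveals at least $k$ positive literals, $A^*$ consists of the variables of the first $k$. Otherwise $A^*$ is the complement of the variables of the first $n-k$ negative literals. By symmetry $A^*$ is uniform. In these two cases, respectively,
\begin{enumerate}[(I)]
\item the chain meets $[x_{A^*},A^*]$, so each of its faces $\rho$ has $\rho\preceq A^*$ or $x_{A^*}\preceq\rho$;
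\item each face $\rho$ of the chain with at most $n-k$ negative literals has $\rho\preceq A^*$.
\end{enumerate}
Call a face \emph{overfull} if it has at least $n-k$ negative literals.

\begin{lemma}\label{lem:cover}\leavevmode
\begin{enumerate}[(a)]
\item If the chain meets an admissible tile in a face that is not overfull, then $A^*\in\cB$.
\item If $|w|\ge k-\ell$, the chain has an overfull face below $w$ with probability $e^{-\Omega(n)}/N$. Hence these faces have total weight $e^{-\Omega(n)}$.
\item The chain meets some admissible tile with probability at most $(b+\eps)/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If the tile is $[C,w]$, then $A^*$ satisfies $C$ or $A^*\subseteq w$.

(b) There are at most $n^\ell$ ways to choose $n-k$ negative literals of $w$. Apply~\eqref{eq:meet} to each, with $r=n-k$.

(c) No overfull face lies below a high point. Every other witness of an admissible tile is contained in a member of $\cB$, so there are at most $n^\ell b$ of them. Now use (a) and (b).
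\end{proof}

\subsection{Stability}

\begin{theorem}\label{thm:stab}
Let $\xi\ge0$, and let $\cA$ be a packing of at least $b-\xi$ admissible tiles. Then $|\cA|\le b+\eps$ and $\partial\cA^+\le O(\xi)+\eps$.
\end{theorem}

\begin{proof}
Let $\Pi$ be the union of the tiles of $\cA^+$, and let $U$ be the set of faces lying above one of their clauses. A face of $U$ that lies below the witness of a tile of $\cA^+$ must be in that tile.

Call a step $\sigma\to\sigma'$, which adds one literal, \emph{wasted} if $\sigma\notin U$, $\sigma'\in U\setminus\Pi$, and $\sigma'$ has at most $n-k$ negative literals. A chain makes at most one wasted step, and if it makes one then it meets no tile of $\cA^+$. It then also has $A^*\in\cB$, for otherwise $[x_{A^*},A^*]\in\cA^+$ and both (I) and (II) are impossible. By Lemma~\ref{lem:cover}(a,b),
\[
\PP(\text{a wasted step})+(1-e^{-\Omega(n)})\frac{|\cA|}N\le\PP(A^*\in\cB)=\frac bN .
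\]
So $|\cA|\le b+\eps$. The chain makes a given step $\sigma\to\sigma'$ with probability at least $\mu(\sigma')/n$, and therefore
\begin{equation}\label{eq:waste}
\sum_{\sigma\to\sigma'\text{ wasted}}\wt(\sigma')\le n(\xi+\eps).
\end{equation}

Consider an edge from $[C,w]\in\cA^+$ to $[C',w']\notin\cA^+$, with $u,v$ as in~\eqref{eq:nbr}. Let
\[
I=\{\rho-u+\ol v:\rho\in[C,w],\ v\notin\rho\}.
\]
This is a Boolean lattice of weight $1-s$. We claim that $\wt(I\setminus\Pi)=\Omega(1)$.

Only two tiles contain $I$. One is $[C',w']$, and the witness of the other satisfies $C$, so neither is in $\cA^+$. Thus each tile of $\cA^+$ that meets $I$ does so in a set on which some optional literal is always present or always absent. Let $\nu$ be the normalized weight on $I$. Each optional literal has probability $s+o(1)$, so each of these sets has measure at most $1-\delta$ for a constant $\delta\in(0,1/2)$. If their total measure exceeded $1-\delta/2$, we could group them into two sets $G_1,G_2$, each of measure at least $\delta/4$. No face of $G_1$ is comparable with a face of $G_2$. Following Seymour~\cite{Sey73}, let $a_1,a_2$ be the measures of the up-set and the down-set generated by $G_1$ in $I$. The FKG inequality gives $\nu(G_1)\le a_1a_2$ and $\nu(G_2)\le(1-a_1)(1-a_2)$. Hence $\sqrt{\nu(G_1)}+\sqrt{\nu(G_2)}\le1$, and so $\nu(G_1)+\nu(G_2)\le1-\delta/2$. This contradiction proves the claim.

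By the claim and Lemma~\ref{lem:cover}(b), there is weight $\Omega(1)$ on faces $\rho\in[C,w]$ that omit $v$, are not overfull, and have $\rho'=\rho-u+\ol v\notin\Pi$. Each such face gives a wasted step. If $\rho'\in U$, then $\rho-u\to\rho'$ is wasted. If $\rho'\notin U$, then $\rho'\to\rho+\ol v$ is wasted. In both cases the step ends at a face of weight $\Omega(\wt(\rho))$. The face $\rho$ determines its tile, and each wasted step arises from $O(n)$ triples $(\rho,u,v)$. By~\eqref{eq:waste}, the number of edges leaving $\cA^+$ is $O(n^2(\xi+\eps))$.
\end{proof}

\section{An upper bound using entropy}\label{s:entropy}

\begin{defn}[Atom, deficiency]
A \emph{$\cB$-function} is the disjunction of all $x_A$ with $A\notin\cB$ and of some clauses belonging to $\cB$. An \emph{atom} of a $\cB$-function $f$ is an admissible tile $[C,w]$ such that
\begin{itemize}
\item no zero of $f$ other than $w$ satisfies $C$, and
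\item no implicant of $f$ that belongs to $\cB$, other than $C$, is satisfied by $w$.
\end{itemize}
The \emph{deficiency} of $f$ is $b$ minus the largest size of a packing of atoms of $f$.
\end{defn}

Either value of $f(w)$ is allowed. When no region is specified, $\cB$ consists of all $k$-sets, and then every $k$-SAT function is a $\cB$-function. For example, if $f$ has a monotone formula, then all $N$ standard tiles are atoms of $f$.

\subsection{The weight of a family}
Let $\cF$ be a nonempty family of $\cB$-functions. A point is \emph{active} if two members of $\cF$ disagree on it. A clause is \emph{active} if it belongs to $\cB$, is an implicant of some member, and is satisfied by an active point. Zeros of $\cB$-functions are open. So an active point is a one of $f\in\cF$ exactly when it satisfies an active clause that is an implicant of $f$.

Let $\Omega=\Omega(\cF)$ be the union of the tiles $[C,w]$ with $C$ and $w$ active, and put $\wt(\cF)=\wt(\Omega)$. Passing to a subfamily can only shrink $\Omega$ and the sets of active points and clauses.

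Choose $f\in\cF$ uniformly. Let $F(\rho)$ indicate that all points above $\rho$ are ones of $f$. For $T\subseteq[n]$, let $\Omega_T$ be the set of faces of $\Omega$ with variable set $T$, let $\theta_T$ be the weight of a face on $T$, and let $F_T=(F(\rho))_{\rho\in\Omega_T}$.

\begin{lemma}\label{lem:shearer}
We have $\log|\cF|\le\sum_T\theta_TH(F_T)\le\sum_T\theta_T|\Omega_T|=\wt(\cF)$.
\end{lemma}

\begin{proof}
Let $X_A$ list the active clauses on the $k$-set $A$ that are implicants of $f$. These lists determine $f$. Suppose $C$ is an active clause on $A\subseteq T$. Any zero of $f$ satisfying $C$ is active. So $C$ is an implicant of $f$ exactly when $F(\rho)=1$ for all $\rho\in\Omega_T$ above $C$. Thus $F_T$ determines $(X_A)_{A\subseteq T}$. Each tile has weight $1$, so $\sum_{T\supseteq A}\theta_T=1$ and Shearer's inequality applies.
\end{proof}

\subsection{Bounded families}
The \emph{gain} $\gamma(C)$ of an active clause is the weight of the faces of $\Omega$ above $C$. The gain $\gamma(w)$ of an active point is the weight of the faces of $\Omega$ below $w$. All gains are at least $1$. We call $\cF$ \emph{$R$-bounded} if all gains are at most $R$.

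We call $\cF$ \emph{shallow} if every active point has size at least $k-\ell$. In that case $\Omega$ is a union of admissible tiles, and Lemma~\ref{lem:cover}(c) gives $\wt(\cF)\le nb$.

A \emph{split} is a pair $(\rho,i)$ where $\rho\in\Omega$ and two active points above $\rho$ differ on $x_i$. Its \emph{children} are $\rho+x_i$ and $\rho+\ol{x_i}$. Both lie in $\Omega$.

\begin{lemma}\label{lem:bounded}
Let $\cF$ be shallow and $R$-bounded, where $R\ge2$, and put $R'=R^{1/s}$.
\begin{enumerate}[(a)]
\item Each active clause is satisfied by at most $R'$ active points.
\item There are at most $n^{O(\log R)}b$ pairs $C\preceq w$ with $C$ and $w$ active.
\item Each face is a child of $O(RR')$ splits.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y$ be the set of active points satisfying a clause $C$ on $A$. Choose $T\supseteq A$ with probability $\theta_T$. Then $\gamma(C)$ is the expected size of the projection of $Y$ to $T$. Each variable lies in $T$ with probability at least $s$. The inequalities of Jensen and Shearer give $\gamma(C)\ge|Y|^s$.

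(b) By (a), the number of active points is at most $\sum_w\gamma(w)\le R'\wt(\cF)\le R'nb$. Suppose an active point $w$ satisfies at least $n^y$ active clauses, where $y$ is an integer. Then $y\le k$ and $n^y\ge\binom{n-k+y}{n-k}$. Apply the Kruskal--Katona theorem to the complements of their variable sets. It gives at least $\binom{n-k+y}{n-t}$ faces of $\Omega$ of length $t$ below $w$, whereas a single tile has $\binom{n-k}{n-t}$. For $k\leq t\le(1-c)n$ the ratio is at least $(1+c)^y$. Hence $R\ge(1+c)^y/2$ and $y=O(\log R)$.

(c) Let $\sigma\in\Omega$ lie below the active point $w$. Let $L$ be the set of literals $u\in\sigma$ such that $\sigma-u$ and the variable of $u$ form a split. For $u\in L$, choose an active clause $C_u\preceq\sigma-u$ and an active point $w_u\succeq\sigma-u+\ol u$. The points $w_u$ are distinct. If $v\in L\setminus C_u$ then $C_u\preceq w_v$, so $|L\setminus C_u|\le R'$ by (a). For each $u\in L$, the faces of $[C_u,w]$ that omit $u$ have weight $1-s$. Any such face omits at most $R'$ members of $L$, and so is counted for at most $R'$ values of $u$. Therefore $(1-s)|L|\le R'\gamma(w)\le RR'$.
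\end{proof}

\begin{lemma}\label{lem:reg}
Let $\eta>0$ and $D\ge\ell$. If $\cF$ has at most $2^Db$ active points and clauses, then it has a $(2D/\eta)$-bounded subfamily $\cF'$ with
\[
\log|\cF'|-\eta\wt(\cF')\ge\log|\cF|-\eta\wt(\cF)-\eps-1 .
\]
\end{lemma}

\begin{proof}
Choose a nonempty $\cG\subseteq\cF$ maximizing $\log|\cG|-\eta\wt(\cG)$, and compute gains in $\cG$. Say that a clause \emph{holds} for $f$ if it is an implicant, and that a point holds for $f$ if it is a zero. Restricting to the functions for which a given active element holds removes from $\Omega$ all faces counted in its gain $\gamma$. By maximality, the element holds for at most a $2^{-\eta\gamma}$ fraction of $\cG$.

Call an element \emph{heavy} if its gain exceeds $2D/\eta$. For at least half of $\cG$, at most $2^{1-D}b$ heavy elements hold. There are $3^n$ faces, so these functions give at most $2^\eps$ different sets of heavy elements that hold. Let $\cF'$ consist of the functions giving the most common one. Each heavy element holds for all members of $\cF'$ or for none, and in either case it is not active in $\cF'$.
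\end{proof}

Call a family \emph{prepared} if it is shallow and $2^{2\ell}$-bounded. This property passes to subfamilies. By Lemma~\ref{lem:bounded}(b), Lemma~\ref{lem:reg} applies to a prepared family with $D=\log^4n$.

\begin{lemma}\label{lem:prep}
Every $\cF$ has a prepared subfamily $\cF'$ with $\log|\cF'|\ge\log|\cF|-\eps-1$.
\end{lemma}

\begin{proof}
We first adapt Ellis's argument~\cite{Ell11} for witnesses in a Hamming ball. Given $f\in\cF$, take a minimal set of implicants belonging to $\cB$ that covers the ones of $f$ of size less than $k-\ell$. Each clause $C$ in this set has a witness $w$ with $d=k-|w|>\ell$. Let $S$ be the set of positive variables of $C$, and put $m=|S|+d\le k$.

Fix $A\in\cB$, and consider the clauses in our set for which $w\subseteq A$ and $A$ satisfies $C$. Their pairs $(S,A\setminus w)$ meet the hypothesis of Bollob\'as's inequality, so their values of $\binom md^{-1}$ sum to at most $1$. Each clause is considered for $\binom{n-2k+m}d\ge(1+c)^\ell\binom md$ sets $A$. So our set has at most $(1+c)^{-\ell}b$ clauses.

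Thus there are at most $2^\eps$ possibilities for $f$ on the points of size less than $k-\ell$. The most common one defines a shallow subfamily, which has weight at most $nb$. Apply Lemma~\ref{lem:reg} to it with $D=2n$ and $\eta=2^{-\ell}$.
\end{proof}

\subsection{Near equality}

\begin{prop}\label{prop:near}
Let $\cF$ be prepared and $R$-bounded, where $2\le R\le n$, and put $\Delta=\wt(\cF)-\log|\cF|$. The following hold for some $K=(R\log n)^{O(1)}$.
\begin{enumerate}[(a)]
\item $\wt(\cF)\le b+K\Delta/n+\eps$.
\item There are a subfamily $\cF'$ and a packing $\cA$ of tiles that are atoms of every member of $\cF'$, with $|\cA|\ge\log|\cF|-K\Delta-\eps$. As $f$ ranges over $\cF'$, the set of clauses of $\cA$ that are implicants of $f$ takes at least $2^{|\cA|-K\Delta-\eps}$ values.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be the sum of $\wt(\rho)$ over all splits $(\rho,i)$. We first show that
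\begin{equation}\label{eq:splits}
X\le(R\log n)^{O(1)}\Delta+\eps .
\end{equation}
Call $\rho\in\Omega$ \emph{typical} if it has length at most $(1-c)n$ and any two active points above it differ in at most $\log^4n$ variables. By Lemma~\ref{lem:bounded}, there are $2^{O(\log^2n)}b$ triples of active $C,w,w'$ with $C\preceq w,w'$. If $w$ and $w'$ differ in more than $\log^4n$ variables, the faces of $[C,w]$ below $w'$ have weight $e^{-\Omega(\log^4n)}$. The faces of $[C,w]$ longer than $(1-c)n$ have weight $e^{-\Omega(n)}$. So the atypical faces have negligible total weight. A typical face $\rho$ is in at most $R'\log^4n$ splits $(\rho,i)$.

If a split $(\rho,i)$ has children $\sigma,\sigma'$, then $F(\rho)=F(\sigma)F(\sigma')$. So for some absolute constant $\delta>0$, either
\[
H(F(\rho))\le1-\delta\qquad\text{or}\qquad H(F(\sigma),F(\sigma'))\le2-\delta .
\]
Lemma~\ref{lem:shearer} gives $\sum_T\theta_T(|\Omega_T|-H(F_T))\le\Delta$. Hence the faces satisfying the first inequality have weight at most $\Delta/\delta$, and they contribute $O(R'\Delta\log^4n)+\eps$ to $X$. The pairs of children in $\Omega_T$ satisfying the second inequality form a graph, with $e_T$ edges say. Its maximum degree is $O(RR')$ by Lemma~\ref{lem:bounded}(c), so it has a matching of size $\Omega(e_T/(RR'))$. Each edge of the matching lowers the trivial bound $H(F_T)\le|\Omega_T|$ by $\delta$. Thus $\sum_T\theta_Te_T=O(RR'\Delta)$. The weight of a face is at most $2/c$ times that of its child, and~\eqref{eq:splits} follows.

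(a) The faces of the chain that lie in $\Omega$ are consecutive. Suppose the chain is at $\rho\in\Omega$ and next reveals $x_i$. If $(\rho,i)$ is not a split, it is equally likely to stay in $\Omega$ or to leave. It leaves at most once, so the expected number of steps of this kind that stay is at most the probability of meeting $\Omega$. The expected number of steps along splits is at most $\mu_0(X/(cn)+\eps)$. Therefore
\[
\mu(\Omega)\le2\,\PP(\text{the chain meets }\Omega)+\mu_0\bigl(X/(cn)+\eps\bigr).
\]
Divide by $\mu_0$ and apply Lemma~\ref{lem:cover}(c) and~\eqref{eq:splits}.

(b) Let $Z$ be the set of active points, and put $\Delta'=\Delta+R'X$. A face of $\Omega$ lies below at most $R'$ active points, and below only one unless it is in a split. Hence
\[
\log|\cF|\le|Z|\le\sum_{w\in Z}\gamma(w)\le\wt(\cF)+R'X=\log|\cF|+\Delta' .
\]
A point satisfying two active clauses has gain at least $2-s$, so there are $O(\Delta')$ such points. Fix the most common values on them. This gives a subfamily $\cF'$ with $\log|\cF'|\ge\log|\cF|-O(\Delta')$, in which each active point satisfies exactly one active clause.

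Suppose $m_1$ active clauses of $\cF'$ have one active point and $m_2$ have more. Then $m_1+m_2\ge\log|\cF'|$ and $m_1+2m_2\le|Z|$. So $m_2=O(\Delta')$ and $m_1=\log|\cF|\pm O(\Delta')$. Let $\cA$ pair each of the $m_1$ clauses with its active point. By the definition of activity, $\cA$ is a packing of atoms of every $f\in\cF'$. The implicants of these functions among the clauses of $\cA$ form at least $2^{-m_2}|\cF'|$ different sets.
\end{proof}

\section{Functions with few atoms}\label{s:atoms}

\begin{prop}\label{prop:boot}
There is a constant $a=a(c)$ with the following property. Let $\max(n,b/n^{50})\le\xi\le b$. Let $\cF$ be a family of $\cB$-functions of deficiency at most $\xi$, with $\log|\cF|\ge b-\xi/\log^an$. Then some $f\in\cF$ has a packing of at least $b-\xi/2$ atoms, at least a third of whose clauses are implicants of $f$.
\end{prop}

\begin{proof}
Put $y=\xi/\log^an$, and note that $\eps+1=o(y)$. The implied constants below do not depend on $a$. By Lemma~\ref{lem:prep}, we may make $\cF$ prepared while reducing $\log|\cF|$ by $o(y)$. For each $f\in\cF$, fix a packing $\cA_f$ of at least $b-\xi$ atoms. Theorem~\ref{thm:stab} gives $\partial\cA_f^+=O(\xi)$.

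\smallskip
\emph{Step 1: predicting the atoms.} Let $\cD_f$ be the symmetric difference of $\cA_f^+$ with the set of all standard tiles. Then $|\cD_f|\le3b$ and $\partial\cD_f=\partial\cA_f^+$. Apply Lemma~\ref{lem:sample} with $d=\lfloor\log n\rfloor$. There are at most $2^\eps$ possible samples, and we restrict $\cF$ to the functions with the most common one. Now $\cA_f$ is the symmetric difference of $\cD_f$ with a fixed set. So there is a single set $\widehat\cA$ of tiles with
\[
|\cA_f\triangle\widehat\cA|=O(\xi\log n)\qquad\text{for all }f\in\cF .
\]

\emph{Step 2: reducing the weight.} Let $\cR$ contain each tile of $\widehat\cA$ independently with probability $n^{-1/2}$. Call the tiles of $(\cR\cap\cA_f)^+$ the \emph{guards} of $f$. Say that a chain is \emph{pinned} by $f$ if it meets a tile of $\cA_f$ and both of the following hold:
\begin{itemize}
\item its last face $\sigma$ before that tile has $\sigma\preceq w'$ and $C'\not\preceq\sigma$ for some guard $[C',w']$;
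\item its first face $\sigma$ after that tile, if there is one, has $C'\preceq\sigma$ and $\sigma\not\preceq w'$ for some guard $[C',w']$.
\end{itemize}

Fix $[C,w]\in\cA_f$, and let $\phi$ be the fraction of its neighbors outside $(\widehat\cA\cap\cA_f)^+$. The sum of $\phi$ over $\cA_f$ is at most $\partial\cA_f^++|\cA_f\setminus\widehat\cA|=O(\xi\log n)$. Condition on the chain meeting $[C,w]$, and use the notation~\eqref{eq:nbr}.

The chain enters the tile by adding a literal $u\in C$. Each literal $v$ of $w$ not yet revealed gives a neighbor that would serve in the first condition. With probability $1-e^{-\Omega(n)}$ there are at least $cn$ such $v$, and by symmetry a random one gives a uniformly random neighbor. If the chain leaves the tile, it does so by adding some $\ol v$, with $v$ uniform. Then each $u\in C$ gives a neighbor that would serve in the second condition. By Markov's inequality, with probability at least $1-4\phi-e^{-\Omega(n)}$, each condition has $\Omega(n)$ candidates in $(\widehat\cA\cap\cA_f)^+$. One of these is a guard with probability $1-e^{-\Omega(\sqrt n)}$.

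So, on average over $\cR$, the chain meets a tile of $\cA_f$ without being pinned with probability $O(\xi\log n)/N$. By Markov's inequality we can fix $\cR$ so that at least half of the functions $f\in\cF$ satisfy
\begin{equation}\label{eq:pinned}
\PP(\text{the chain is pinned by }f)\ge\frac{b-O(\xi\log n)}N,\qquad|\cR\setminus\cA_f|=O\Bigl(\frac{\xi\log n}{\sqrt n}\Bigr).
\end{equation}
Since $|\cR|\le n^{51}\xi$, there are $2^{O(\xi n^{-1/2}\log^2n)}=2^{o(y)}$ possibilities for $\cR\setminus\cA_f$. Hence some subfamily $\cF_1$ with $\log|\cF_1|\ge b-2y$ consists of functions that satisfy~\eqref{eq:pinned} and have the same guards.

Each guard $[C',w']$ is an atom of every member of $\cF_1$, or is a standard tile outside $\cB$. In both cases no active clause of $\cF_1$ other than $C'$ lies below $w'$, and no active point other than $w'$ lies above $C'$. Fix $f\in\cF_1$. A chain pinned by $f$ therefore meets $\Omega(\cF_1)$ only inside its tile of $\cA_f$. By~\eqref{eq:pinned} and Lemma~\ref{lem:cover}(c), the chain meets $\Omega(\cF_1)$ without being pinned with probability $O(\xi\log n)/N$.

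When the chain enters $\Omega(\cF_1)$, it lies below $2^{O(\ell)}$ active points, by Lemma~\ref{lem:bounded}(a). Each of them survives each further step with probability $1/2$. So the chain stays for more than $\log^3n$ steps with conditional probability $2^{-\Omega(\log^3n)}$. Altogether,
\begin{equation}\label{eq:wt1}
\wt(\cF_1)\le|\cA_f|+O(\xi\log^4n)+\eps\le b+O(\xi\log^4n).
\end{equation}

\emph{Step 3: bounding the gains.} Choose a small constant $\kappa>0$ so that Proposition~\ref{prop:near} has $K\le n/2$ whenever $R\le2n^\kappa\log^4n$. Suppose that $n^{-\kappa}\le\eta\le1/2$ and that a prepared family $\cG$ satisfies
\begin{equation}\label{eq:lagr}
\log|\cG|-\eta(\wt(\cG)-b)\ge b-O(y).
\end{equation}
Lemma~\ref{lem:reg} gives a $(2\eta^{-1}\log^4n)$-bounded subfamily $\cG'$ that also satisfies~\eqref{eq:lagr}. Put $\Delta=\wt(\cG')-\log|\cG'|\ge0$. Then~\eqref{eq:lagr} and Proposition~\ref{prop:near}(a) give
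\[
\Delta-O(y)\le(1-\eta)(\wt(\cG')-b)\le\Delta/2+\eps .
\]
So $\Delta=O(y)$, and both $\wt(\cG')$ and $\log|\cG'|$ are $b\pm O(y)$.

By~\eqref{eq:wt1}, this argument applies to $\cF_1$ with $\eta=n^{-\kappa}$. The resulting family satisfies~\eqref{eq:lagr} with $\eta=1/2$, so the argument applies again. We obtain a $(4\log^4n)$-bounded family of size $2^{b\pm O(y)}$ with $\Delta=O(y)$. For this family $K=\log^{O(1)}n$, so $K\Delta=o(\xi)$ if $a$ is large enough. Proposition~\ref{prop:near}(b) gives a packing $\cA$ of at least $b-\xi/2$ atoms on which $2^{(1-o(1))|\cA|}$ sets of implicants occur. One of these sets has size at least $|\cA|/3$.
\end{proof}

\begin{cor}\label{cor:def}
If $\xi\ge\max(n,b/n^{50})$, then at most $2^{b-\xi/\log^{a+1}n}$ $\cB$-functions have deficiency at least $\xi$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:boot}, for each integer $\xi'$ with $\xi\le\xi'\le b$, fewer than $2^{b-\xi'/\log^an}$ functions have deficiency exactly $\xi'$. Sum over $\xi'$.
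\end{proof}

Call a $k$-SAT function \emph{centered} if at least $(1-n^{-48})N$ standard tiles are atoms of it.

\begin{cor}\label{cor:center}
All but at most $2^{N-N/n^{51}}$ of the $k$-SAT functions become centered after negating some variables, and have implicants on at least $N/4$ different variable sets.
\end{cor}

\begin{proof}
Take $\xi=N/n^{50}$. By Proposition~\ref{prop:boot} and Corollary~\ref{cor:def}, all but $2^{N-N/n^{51}}$ functions have a packing $\cA$ of at least $N-\xi$ atoms, a third of whose clauses are implicants. Theorem~\ref{thm:stab} gives $|\cA|\le N+\eps$ and $\partial\cA=O(\xi)$. Summing~\eqref{eq:gap} over the centers shows that $(1-O(n^{-49}))N$ tiles of $\cA$ share a center. These tiles have distinct variable sets, and negating variables makes them standard.
\end{proof}

\section{A lower bound}\label{s:lower}

\begin{prop}\label{prop:lower}
For $2\le k\le(1/2-c)n$, we have $\SAT(k;n)\ge(1-o(1))2^{n+N}e^\lambda$.
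\end{prop}

\begin{proof}
The \emph{star} of a $(k-1)$-set consists of its $k$-supersets. Consider pairs $(\cS,\cG)$, where $\cS$ is a family of $(k-1)$-sets with disjoint stars, and $\cG$ is a family of $k$-sets that omits at most one member of each of these stars. For $S\in\cS$, choose $i\notin S$ so that $\cG$ contains every member of the star other than $S\cup\{i\}$. Take the clause with positive literals on $S$ and the literal $\ol{x_i}$. Let $f$ be the disjunction of these clauses and of all $x_A$ with $A\in\cG$. The ones of $f$ are the members of $\cS$ and the supersets of members of $\cG$. So different pairs give different functions.

Put $\theta=(n-k+2)2^{-(n-k+1)}$ and $M=\binom n{k-1}$. Then $\lambda=\theta M$ and $n^2\theta^2M=o(1)$. If each $(k-1)$-set is chosen independently with probability $\theta/(1+\theta)$, the chosen stars are disjoint with probability at least $1-n^2\theta^2M$. So the number of pairs is
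\[
2^N\sum_\cS\theta^{|\cS|}=(1-o(1))2^N(1+\theta)^M=(1-o(1))2^Ne^\lambda .
\]

For a uniformly random pair, $\EE|\cS|\le(1+o(1))\theta M$, so $|\cS|\le N/n^3$ with probability $1-o(1)$. Given $\cS$, the $k$-sets outside the stars lie in $\cG$ independently with probability $1/2$. By Chernoff's bound, with probability $1-o(1)$ every $i$ lies in at least $kN/(3n)$ members of $\cG$. In that case $f$ increases along at least $kN/(3n)-|\cS|$ edges of the cube in direction $i$, and decreases along at most $|\cS|$. So for every $i$, a strict majority of the ones of $f$ have $x_i=1$. The $2^n$ negations of all such functions are therefore distinct.
\end{proof}

\section{Nearly unate functions}\label{s:linear}

Let $P(f)$ be the family of $k$-sets that satisfy a non-monotone implicant of $f$. Let $p(f)$ be the minimum of $|P(f')|$ over all $f'$ obtained from $f$ by negating variables. The case $\beta=0$ below is the upper bound in Theorem~\ref{thm:main} for $k\ge cn$. The other case is needed in Section~\ref{s:small}.

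\begin{prop}\label{prop:linear}
For $\beta\in\{0,n^{-60}\}$, summing over all $k$-SAT functions,
\[
\sum_f2^{\beta p(f)}\le(1+o(1))\,2^{n+N}\exp(2^{\beta n}\lambda).
\]
\end{prop}

We will encode each centered function by a set of \emph{defects}. Each defect has a \emph{support}, which is a family of $k$-sets.

\subsection{Components}
Let $f$ be centered. Among its packings of atoms with at least $N/2$ standard tiles, fix a largest one, $\cA$. Let $E$ be the family of $k$-sets whose standard tile is not in $\cA$. Theorem~\ref{thm:stab} and~\eqref{eq:gap} give $|E|=O(N/n^{47})$.

The \emph{block} of a non-monotone clause is the family of $k$-sets satisfying it. The block of a high point is the family of its $k$-subsets. A block induces a Johnson graph $J(m,j)$ with $0<j<m$ and $m\ge k$. So it is connected, and each of its members lies in a clique of size at least $k/2$ within it.

\begin{lemma}\label{lem:blocks}
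The family $E$ is the union of the blocks of the non-monotone implicants of $f$, the high zeros of $f$, the non-monotone clauses of $\cA$, and the high witnesses of $\cA$.
\end{lemma}

\begin{proof}
The standard tile of $A$ fails to be an atom exactly when $A$ lies in a block of the first two kinds. It violates the packing condition with a different tile of $\cA$ exactly when $A$ lies in a block of the last two kinds. If neither happens, it is in $\cA$ by maximality.
\end{proof}

From now on, ``block'' means one of these blocks. Join two members of $E$ if their distance is at most $2\ell$. A connected component of the resulting graph is \emph{large} if it has at least $n^4$ members, and \emph{small} otherwise. Each block lies in one component.

\subsection{Large components}
Let $\cK$ be a large component. By~\eqref{eq:gap}, $\partial\cK\ge|\cK|/(2n)\ge n^3/2$.

Apply Lemma~\ref{lem:sample} with $d=20$. It gives $\cS\subseteq\cK$ of size $O(|\cK|/n^5)$ such that all but $O(\partial\cK)$ members of $\cK$ are within distance $20$ of $\cS$. Among the members at distance more than $21$ from $\cS$, take a maximal set with pairwise distances at least $3$. These lie in disjoint cliques of size at least $k/2$, consisting of members of $\cK$ at distance more than $20$ from $\cS$. Adding them to $\cS$, we obtain a \emph{net} $\cN\subseteq\cK$ with
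\[
|\cN|=O(\partial\cK/n).
\]
The \emph{region of $\cK$} is the family $\cB$ of $k$-sets within distance $21$ of $\cN$. It contains $\cK$, and $b\le n^{42}|\cN|=o(N)$. Regions of different components are disjoint. A block that comes within distance $\ell$ of $\cB$ lies in $\cK$.

Let $f_\cB$ be the $\cB$-function formed from the implicants of $f$ that belong to $\cB$.

\begin{lemma}\label{lem:large}
The functions $f$ and $f_\cB$ have the same implicants belonging to $\cB$. The deficiency of $f_\cB$, as a $\cB$-function, is $\Omega(\max(n^3,n|\cN|))$.
\end{lemma}

\begin{proof}
In this proof, ``open'' and ``admissible'' refer to $\cB$. We make two observations.
\begin{enumerate}[(i)]
\item \emph{If a zero of $f$ or a witness of $\cA$ satisfies a clause belonging to $\cB$, then it is open.} This is clear unless the point is high. In that case its block meets $\cB$, and so lies in $\cK$.
\item \emph{If $[C,w]$ is admissible, and $C'\preceq w$ is an implicant of $f$ or a clause of $\cA$, then $C'$ belongs to $\cB$.} If $|w|\ge k$, some $k$-subset of $w$ satisfies $C'$, and this set is in $\cB$. If $w$ is low, then $C'$ is non-monotone, and $C$ and $C'$ are satisfied by $k$-supersets of $w$, which are within distance $\ell$ of each other. In both cases either $C'=x_A$ with $A\in\cB$, or the block of $C'$ lies in $\cK$.
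\end{enumerate}
An open zero of $f$ is a zero of $f_\cB$, so (i) proves the first assertion. Together with (ii), it also shows that every atom of $f_\cB$ is an atom of $f$.

Let $\cA_\cB$ be the set of admissible tiles in $\cA$, and let $\cA'$ be any packing of atoms of $f_\cB$. Take $[C,w]\in\cA'$ and $[C',w']\in\cA\setminus\cA_\cB$. By (i), $C'$ does not belong to $\cB$. So $C'\not\preceq w$ by (ii). If we had $C\preceq w'$, then $[C,w']$ would be admissible by (i), and (ii) would again be contradicted. Hence $(\cA\setminus\cA_\cB)\cup\cA'$ is a packing of atoms of $f$. It has at least $N-|E|-b\ge N/2$ standard tiles, so $|\cA'|\le|\cA_\cB|$.

The deficiency of $f_\cB$ is therefore at least $b-|\cA_\cB|$. The standard tiles missing from $\cA_\cB^+$ are exactly those of $\cK$, so $\partial\cA_\cB^+\ge\partial\cK$. Since $\partial\cK\ge b/(2n^{43})$, Theorem~\ref{thm:stab} gives $b-|\cA_\cB|=\Omega(\partial\cK)$.
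\end{proof}

We call $(\cN,f_\cB)$ a \emph{large defect}, with support $\cB$. A net becomes connected when sets at distance at most $2\ell+42$ are joined. So there are at most $N2^{O(m\log^3n)}$ possible nets of size $m$. By Lemma~\ref{lem:large} and Corollary~\ref{cor:def}, the sum over all possible large defects satisfies
\begin{equation}\label{eq:largesum}
\sum2^{-(1-\beta)b}\le\sum_{m\ge1}N\,2^{O(m\log^3n)-\Omega(\max(n^3,nm))/\log^{a+1}n}=o(1).
\end{equation}

\subsection{Small components}
Call an implicant of $f$ \emph{regional} if it belongs to the region of a large component. Any other implicant is satisfied by no $k$-set in these regions, and if it is non-monotone then its block lies in a small component. Let $Y$ consist of
\begin{itemize}
\item the low points that satisfy a non-regional implicant, and
\item the high zeros of $f$ that contain a $k$-set $A$ outside the regions with $f(A)=1$.
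\end{itemize}
A low point is a one of $f$ exactly when it satisfies a regional implicant or lies in $Y$. Any other point is a one exactly when it satisfies a regional implicant, or it is not in $Y$ and contains a $k$-set $A$ outside the regions with $f(A)=1$. So $f$ is determined by its large defects, the set $Y$, and its values on the $k$-sets outside the regions.

For $w\in Y$, let $\Gamma(w)$ be the family of $k$-sets that contain or are contained in $w$. Each $w\in Y$ comes from a block with fewer than $n^4$ members. If $w$ is low, its implicant therefore has at most four negative literals. In all cases $|w|$ differs from $k$ by at most $4$, and $\Gamma(w)$ lies within distance $4$ of a small component.

Join $w,w'\in Y$ if $\Gamma(w)$ meets $\Gamma(w')$, and call the connected pieces \emph{clusters}. For a cluster, let $\Gamma$ be the union of its sets $\Gamma(w)$. The cluster and the values of $f$ on $\Gamma$ form a \emph{small defect}, with support $\Gamma$. The supports of all the defects of $f$, large and small, are disjoint, and they cover $P(f)$.

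\begin{lemma}\label{lem:small}
The sum of $2^{-(1-\beta)|\Gamma|}$ over all possible small defects is at most $2^{\beta n}\lambda+o(1)$.
\end{lemma}

\begin{proof}
Consider a small defect, and put $g=|\Gamma|$. All of $\Gamma$ is within distance $4$ of a single small component, so the cluster has $n^{O(1)}$ points. By Lemma~\ref{lem:expand}, it has $O(g/n^d)$ points of size $k\pm d$. Joined points have Hamming distance at most $8$. So for given $g$ there are at most $Nn^{O(g/n)}$ possible clusters.

Suppose $A\in\Gamma$ is a one of $f$ contained in a high point of the cluster. Then $A$ satisfies a non-monotone, non-regional implicant, and so does one of its $(k-1)$-subsets. That subset is in the cluster. Hence every one of $f$ in $\Gamma$ contains a low point of the cluster, and every cluster has a low point.

For each low point, of size $k-d$ say, record the negated variables of a non-regional implicant that it satisfies. The $k$-supersets avoiding these variables are ones of $f$, and at most $4n^{d-1}$ supersets remain. So there are $n^{O(g/n)}$ possibilities for the values of $f$ on $\Gamma$.

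Unless the cluster is a single $(k-1)$-set, we have $g\ge n$. Indeed, a point of size $k\pm d$ with $d\ge2$ gives $g=\Omega(n^2)$. Two $(k-1)$-sets give $g\ge2(n-k+1)-1$. A $(k-1)$-set and a $(k+1)$-set give $g\ge(n-k+1)+(k+1)-2$. As $N\le2^{n-\Omega(n)}$, these clusters contribute at most
\[
\sum_{g\ge n}Nn^{O(g/n)}2^{-(1-\beta)g}=o(1).
\]

Finally, suppose the cluster is a single $(k-1)$-set $S$. Its implicant has exactly one negative literal, since otherwise a subset of $S$ of size $k-2$ would be in the cluster too. So at most one member of the star of $S$ is a zero. This leaves $n-k+2$ possibilities for each $S$, and these defects contribute at most $2^{\beta n}\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
A centered function is determined by its set of defects and its values on the $k$-sets outside their supports. Therefore
\[
\sum_{f\text{ centered}}2^{\beta|P(f)|}\le2^N\prod_{\text{defects}}\bigl(1+2^{-(1-\beta)|\text{support}|}\bigr)\le2^N\exp(2^{\beta n}\lambda+o(1)),
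\]
by~\eqref{eq:largesum} and Lemma~\ref{lem:small}. Negating variables multiplies this by at most $2^n$. By Corollary~\ref{cor:center}, the remaining functions contribute at most $2^{N-N/n^{51}+\beta N}=o(2^N)$.
\end{proof}

\section{Smaller values of $k$}\label{s:small}

Let $\delta>0$ be a sufficiently small absolute constant, and let $k_0$ be sufficiently large in terms of $\delta$. Fix $k\ge k_0$ and put $n_0=\lceil k/\delta\rceil$. With $c=\delta/2$, the earlier results apply on $n_0$ variables to clauses of length $k$ and of length $k-1$. In both cases $\lambda\to0$ as $k\to\infty$.

For $T\subseteq[n]$, let $f_T$ be the function of the variables in $T$ given by the implicants of $f$ that use only those variables. These are exactly the implicants of $f_T$. For $n\ge n_0$, define
\[
q(f)=\frac N{\binom{n_0}k}\,\EE_T\,p(f_T),\qquad\Xi_n=\sum_f2^{q(f)/n^{60}},
\]
where $T$ is a uniformly random $n_0$-subset of $[n]$. Negating variables does not change $q(f)$. Also $q(f)\le|P(f)|$, because each member of $P(f_T)$ is a member of $P(f)$ contained in $T$.

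\begin{prop}\label{prop:small}
For $n\ge n_0$ we have $\Xi_n\le2^{n+N+1}$. For $n>n_0$ we have $\Xi_n\le(1+o(1))2^{n+N}$ as $n\to\infty$, uniformly in $k$.
\end{prop}

\subsection{Two estimates for a single variable}
Let $n>n_0$ and $N'=\binom{n-1}{k-1}$. By the choice of $\delta$ and $k_0$, we have $N'\ge2^{10k}$ and $N'\ge n^{1200}$. For a literal $u$, let $t_u$ be the number of implicants of $f$ that contain $u$, and let $m_u$ be the number of variable sets that they occupy.

\begin{lemma}\label{lem:product}
For every literal $u$, we have $m_u\,t_{\ol u}^{1/4}\le k\,q(f)N'$.
\end{lemma}

\begin{proof}
Let $A,A'$ be uniformly random $k$-sets containing the variable of $u$, conditioned on $|A\cap A'|=r$. Let $\psi_r(f)$ be the expectation of the following quantity: it is the number of implicants on $A'$ containing $\ol u$ if some implicant on $A$ contains $u$, and it is $0$ otherwise. Without the conditioning the expectation is $m_ut_{\ol u}/N'^2$. So we can choose $r$ with $\psi_r(f)\ge m_ut_{\ol u}/N'^2$. We have $\psi_r(f)=\EE\,\psi_r(f_T)$, where $T$ is now a random $n_0$-set containing the variable of $u$.

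Fix $T$, put $p=p(f_T)$, and negate variables so that $|P(f_T)|=p$. A clause with $j\ge1$ negative literals is satisfied by $\binom{n_0-k}j$ of the $k$-sets in $T$, and each such set satisfies $\binom kj\binom{n_0-k}j$ such clauses. So $f_T$ has at most $p\binom kj$ implicants with $j$ negative literals. If it has any, then $\binom kj\le\binom{n_0-k}j\le p$. Thus $f_T$ has at most $kp^2$ non-monotone implicants, and at most $1+kp^2$ implicants on any one $k$-set.

Put $N_0'=\binom{n_0-1}{k-1}$. One of $u,\ol u$ is negative, so $N_0'\psi_r(f_T)\le kp^2(1+kp^2)\le(kp)^4$. Also $N_0'\psi_r(f_T)\le t_{\ol u}$. Together these give $N_0'\psi_r(f_T)\le t_{\ol u}^{3/4}kp(f_T)$. The condition on $T$ has probability $n_0/n$, so $\EE\,p(f_T)\le q(f)N_0'/N'$. Hence $\psi_r(f)\le t_{\ol u}^{3/4}kq(f)/N'$, as required.
\end{proof}

\begin{lemma}\label{lem:sparse}
At most $2^{N'(1-n^{-52})}$ of the $(k-1)$-SAT functions on $n-1$ variables have implicants on fewer than $N'/10$ variable sets.
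\end{lemma}

\begin{proof}
Choose such a function $g$ uniformly, and independently choose an $n_0$-set $T$ of its variables. Put $N_1=\binom{n_0}{k-1}$. By Markov's inequality, $g_T$ has implicants on at least $N_1/4$ variable sets with probability at most $2/5$. Proposition~\ref{prop:linear} and Corollary~\ref{cor:center} give
\[
\EE_TH(g_T)\le1+\tfrac25(N_1+n_0+1)+\tfrac35N_1(1-n_0^{-51})\le N_1(1-n^{-52}).
\]
Shearer's inequality, applied to the lists of implicants on the $(k-1)$-sets, gives $H(g)\le(N'/N_1)\EE_TH(g_T)$.
\end{proof}

\subsection{Functions with few non-monotone implicants}
Here we can afford to count minimal formulae. The forbidden configurations and the bound from small witnesses below come from~\cite[Section 8]{IK12} and~\cite[Section 7]{DMZ}.

\begin{lemma}\label{lem:few}
The functions with $q(f)<n^{63}$ that have between $1$ and $n^{258}$ non-monotone implicants contribute $o(2^N)$ to $\Xi_n$.
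\end{lemma}

\begin{proof}
The implied constants in this proof are absolute. Take a minimal formula for $f$, with monotone part $G_0$ and non-monotone part $G_1\ne\emptyset$. There are at most $2^{2n^{259}}$ choices of $G_1$, and each $f$ contributes at most $2^{n^3}$.

Fix $G_1$. Let $P'$ be a family of $k$-sets, each satisfying a clause of $G_1$ with at most $j$ negative literals. Let $\sigma$ be the number of $(k-1)$-subsets of members of $P'$. We claim that the number of choices of $G_0$ is at most
\begin{equation}\label{eq:tuples}
2^{N-\sigma/(k(j+1)2^{j+1})}.
\end{equation}
Let $A\in P'$ satisfy such a clause, with negated variables $J$, and let $S$ be a $(k-1)$-subset of $A$. A witness for $x_A$ must contain an element of $J$. So $G_0$ cannot contain the clauses on all of the sets $A$ and $S\cup\{i\}$, $i\in J$. Take a maximal collection of disjoint configurations of this form, and say it has $m$ members. Every set in a configuration contains its $S$. By maximality, each of the $\sigma$ sets $S$ lies in one of the at most $(j+1)m$ sets used. So $m\ge\sigma/(k(j+1))$. At most $2^N(1-2^{-j-1})^m$ choices of $G_0$ avoid these configurations, which proves~\eqref{eq:tuples}.

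Suppose a clause of $G_1$ has $j>300$ negative literals. Its block has $\sigma\ge\binom{n-k}{j-1}$, and $2^{-j}\binom{n-k}{j-1}$ increases with $j\le k$. So~\eqref{eq:tuples} is at most $2^{N-\Omega(n^{298})}$. Next suppose some witness has size at least $k+\sqrt n$. It has at least $n^{300}$ subsets of size $k$, and at most one of them carries a clause of $G_0$. This leaves at most $2^n(N+1)2^{N-n^{300}}$ choices of $G_0$. Both cases contribute $o(2^N)$, so we exclude them.

The \emph{root} of a clause is its set of positive variables. Let $y_j$ be the number of roots of size $k-j$ in $G_1$, and put $g=\sum_{j\le300}y_jn^j$. Then $n\le g\le n^{560}$. Every member of $P(f)$ contains a low one of $f$, and hence a root. So $q(f)\le|P(f)|\le g$.

Consider the clauses of $G_1$ that share a root of size $k-j$ and $j-1$ negative literals. A witness for one of them contains the root and the remaining variable of each of the others. So there are at most $2\sqrt n$ such clauses, and at most $2n^{j-1/2}$ clauses with that root. For given $g$, the number of choices of $G_1$, multiplied by $2^{g/n^{60}}$, is therefore at most
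\begin{equation}\label{eq:cost}
2^{g(h(k/n)+O(n^{-1/2}\log n))}.
\end{equation}

Let $P'$ consist of all $k$-sets that satisfy a clause of $G_1$. By Lemma~\ref{lem:expand}, the roots of size $k-j$ have $\Omega(y_jn^j)$ supersets of size $k$. At most $jy_jn^{j-1}$ of these are outside $P'$. Hence $\Omega(g)\le|P'|\le g$. Write $|P'|=\binom{k+r}k$ with $r\ge0$ real. The Kruskal--Katona theorem gives $\sigma\ge k|P'|/(r+1)$, so~\eqref{eq:tuples} is at most $2^{N-\Omega(g/(r+1))}$.

If $k\ge n^{1/3}$, then $|P'|\le n^{560}$ forces $r=O(1)$, while $h(k/n)\le h(\delta)$ is as small as we wish. If $k_0\le k<n^{1/3}$, then $r\le n^{0.1}$, while $h(k/n)=O(n^{-1/2})$. In both cases, multiplying by~\eqref{eq:cost} and summing gives a total of at most $\sum_{g\ge n}2^{N-\Omega(g/n^{0.1})}=o(2^N)$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
For $n=n_0$ we have $q=p$, and Proposition~\ref{prop:linear} applies. Let $n>n_0$ and assume the first bound for $n-1$.

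Put $\beta=(n-1)^{-60}$, and choose $f$ with probability proportional to $2^{\beta q(f)}$. Write $f_i=f_{[n]\setminus\{i\}}$. Shearer's inequality gives $(n-k)H(f)\le\sum_iH(f_i)$, and the definition of $q$ gives $(n-k)q(f)=\sum_iq(f_i)$. By Jensen's inequality, $H(f_i)+\beta\EE q(f_i)\le\log\Xi_{n-1}$. Therefore
\[
\log\sum_f2^{\beta q(f)}=H(f)+\beta\EE q(f)\le\frac n{n-k}\log\Xi_{n-1}\le N+2n .
\]
Since $\beta-n^{-60}\ge n^{-61}$, the functions with $q(f)\ge n^{63}$ contribute at most $2^{N+2n-n^2}$ to $\Xi_n$. For all other functions, Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:prod}
m_u\,t_{\ol u}^{1/4}\le n^{64}N'\qquad\text{for every literal }u .
\end{equation}

Suppose some literal $u$, on $x_i$ say, has $m_{\ol u}\le m_u<N'/10$. Then~\eqref{eq:prod} gives $m_{\ol u}^{5/4}\le n^{64}N'$, so $t_{\ol u}\le2^km_{\ol u}\le N'/n^{60}$. Deleting $u$ from the implicants that contain it leaves exactly the implicants of a $(k-1)$-SAT function, which is counted by Lemma~\ref{lem:sparse}. That function, the implicants containing $\ol u$, and $f_i$ together determine $f$. So these functions contribute at most
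\[
2^{n^3}\cdot2n\cdot2^{N'(1-n^{-52})}\cdot2^{2nN'/n^{60}}\cdot2^{N-N'+n}=o(2^N).
\]

For each remaining function, we can negate variables so that $m_u\ge N'/10$ for every positive literal $u$. By~\eqref{eq:prod}, it then has at most $n(10n^{64})^4\le n^{258}$ non-monotone implicants. At most $2^N$ functions have none, and these have $q(f)=0$. Lemma~\ref{lem:few} covers the rest. Hence $\Xi_n\le(1+o(1))2^{n+N}$. This is at most $2^{n+N+1}$ because $n>k_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is Proposition~\ref{prop:lower}. For $k\ge\delta n/2$, the upper bound is Proposition~\ref{prop:linear} with $\beta=0$ and with $\min(c,\delta/2)$ in place of $c$. For $k_0\le k<\delta n/2$, it follows from Proposition~\ref{prop:small}, since $\SAT(k;n)\le\Xi_n$. For $2\le k<k_0$, it follows from Theorem~\ref{thm:fixed}.
\end{proof}

\end{document}
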